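\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}} \newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}} \newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}} \newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}} \newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}} \newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lb}{\langle} \newcommand{\rb}{\rangle}
\newcommand{\ls}{\lesssim} \newcommand{\gs}{\gtrsim}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up in the energy space for the defocusing NLS]{Blow-up in the
energy space for defocusing energy-subcritical and critical Schr\"odinger
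equations on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed manifold of dimension $d\geq 11$. We consider the
defocusing Schr\"odinger equation with the nonlinearity $|u|^\alpha u$,
smoothly cut off near $u=0$, for any energy-subcritical or energy-critical
exponent $0<\alpha\leq 4/(d-2)$. We construct a smooth metric on $M$ for which
some smooth initial data, arbitrarily small in $H^1\cap L^\infty$, lead to
blow-up in finite time. All but an arbitrarily small fraction of the energy
escapes to infinite frequency. In particular, for these data there is no global
solution which is continuous with values in $H^1(M)$.
\end{abstract}
\maketitle

\section{Introduction and main result}\label{sect:intro}
\noindent
Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $d\geq3$, with
Laplace--Beltrami operator $\Delta$. We study the Cauchy problem
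\begin{equation}\label{eq:nls}
i\partial_tu+\Delta u=F(u),\qquad u|_{t=0}=\phi,
\end{equation}
where $F(u)=f(|u|^2)u$ is a smoothed defocusing power:
\begin{equation}\label{eq:f}
f\geq0,\qquad f=0\text{ near }0,\qquad f(\rho)=\rho^{\alpha/2}\text{ for large }\rho .
\end{equation}
We assume that $f$ is of Gevrey class $2$, that is,
$|f^{(m)}|\leq C^{m+1}m!^2$ on compact sets. The set on which
$F(u)\neq|u|^\alpha u$ may be an arbitrarily small disc. With
$G(\rho)=\int_0^\rho f$, smooth solutions conserve the $L^2$ norm and the energy
\begin{equation}\label{eq:e}
\mathbf e(u)=\tfrac12\int_M|\nabla u|^2+G(|u|^2)\,dx ,
\end{equation}
so they stay bounded in $H^1(M)$. The problem is energy-subcritical if
$\alpha<4/(d-2)$, and energy-critical if $\alpha=4/(d-2)$.

On $\R^d$ the subcritical problem is globally well-posed in $H^1$
\cite{GV,Ka}, and so is the problem with the critical power \cite{CKSTT08,Vi}.
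Burq--G\'erard--Tzvetkov \cite{BGT04,BGT05} began a systematic study of the
extent to which this depends on the geometry. They solved the subcritical
problem on all compact surfaces and on $\mathbb S^3$ and
$\mathbb S^2\times\mathbb S^1$. For the critical power, Herr \cite{H} proved
small data global well-posedness on three-dimensional Zoll manifolds, and
Pausader--Tzvetkov--Wang \cite{PTW} treated large data on $\mathbb S^3$. For
tori see \cite{HTT,IP,Kw}. The $H^1$ theory on compact manifolds of dimension
$d\geq4$ is stated as an open problem in \cite[Section 1]{BGT05}. It is known
that the flow on $\mathbb S^6$ is not uniformly continuous in $H^1$
\cite{BGT02}, but such an instability leaves open whether global solutions
exist. We prove that in general they do not.

\begin{theorem}\label{thm:main}
Let $M$ be a smooth closed manifold of dimension $d\geq11$, let
$0<\alpha\leq4/(d-2)$, and let $F$ be as above. There are a smooth metric $g$ on
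$M$ and data $\phi\in C^\infty(M)$, arbitrarily small in $H^1\cap L^\infty$, for
which the solution of \eqref{eq:nls} blows up at a finite time $T$. For these
data, \eqref{eq:nls} has no solution in $C([0,T];H^1(M))$.
\end{theorem}

Theorem \ref{thm:tech} below is more precise: the weak limit of $u(t)$ as
$t\to T$ retains an arbitrarily small fraction of the energy. The metric is
built for the purpose and depends on $F$, and the proof uses that $F$ vanishes
near the origin. We make no claim about round spheres, about $d\leq 10$, or
about the unsmoothed power.

For energy-supercritical defocusing equations, blow-up was proved by Tao
\cite{T18} for systems and by Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS}
in the scalar case, see also \cite{CGSS,BCGS,OAI}. These results rely on
supercritical scaling. Tao \cite{T16w} has also shown that in high dimensions
wave systems with suitable bounded nonlinearities can lose higher regularity.
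The singularity in Theorem \ref{thm:main} occurs at the level of the energy,
and in the subcritical case it is impossible on $\R^d$.

The proof is based on a cascade of resonant interactions. The frequencies
involved form approximate rectangles, as in the work of
Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT10}, and the pattern
$\kappa\mapsto(1+i)\kappa$ is that of Carles--Faou \cite{CF}. On $\T^2$ an
infinite cascade takes infinite time, see \cite{Ch} for recent work. In our
metric the modes concentrate on a submanifold of codimension five, so that at
fixed energy the interactions become faster as the frequency grows.

In stage $k$ a wave of frequency $2^{k/2}$ (the \emph{pump}) passes almost all
its energy to a wave of frequency $2^{(k+1)/2}$ (the \emph{signal}), and
produces a third wave of negligible energy (the \emph{idler}). The signal grows
from a seed of size $e^{-k^2}$ in the initial data. The waves drift along one
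coordinate $z$ without dispersion, like the guiding center of a charge in a
strong magnetic field. Exponentially small changes of the metric along the
$z$-axis then control the velocity and the phase of each wave separately. We use
this to make each conversion almost complete, to remove what is left over, and
to shorten the pulse without losing energy.

The terminology, and the idea of amplifying a short pulse by a longer one, come
from nonlinear optics. Designing a cascade stage by stage is in the spirit of
\cite{T16}. We obtain exponentially small errors by an iteration of the type
used in \cite{Ne,Th}. The exact solution is found by solving backwards from the
blow-up time, as in \cite{Me,BW}.

The paper is organized as follows. Section \ref{sect:not} introduces the metric,
the frequencies and the function spaces. Section \ref{sect:zone} treats a single
conversion, and Section \ref{sect:casc} joins the conversions into an
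approximate solution. Section \ref{sect:main} contains the precise statement of
the main result and its proof. Two lemmas on Gevrey norms are proved in the
Appendix.

\section{Notation and function spaces}\label{sect:not}
\noindent
We fix, in this order, small constants $\eta,\theta>0$, a large constant $B$, and
a large integer $k_0$. Stages are indexed by $k\geq k_0$, and
$N=N_k=2^{k/2}$. All estimates are uniform in $k$ and $k_0$. The bounds
$k^{O(1)}$ and $N^{o(1)}$ may depend on $F,\eta,\theta,B$. In $N^{C\theta}$ the
constant $C$ is absolute. A function is called \emph{moderate} if its
derivatives of each order $m\geq 0$ are bounded by $K^{m+1}m!^2$, where
$K=k^{O(1)}$. There are moderate cutoff functions at every scale $k^{-O(1)}$.
We write $D=-i\partial$.

\subsection{The metric}
Let
\[
\mathcal U=\T^2_x\times\T^2_{x'}\times\T^{d-10}_{x''}\times
\{y=(y_1,y')\in\R\times\R^4:|y|<1\}\times(-1,1)_z .
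\]
A torus embeds in Euclidean space as a hypersurface, so $\mathcal U$ is
diffeomorphic to an open subset of $M$. Put $s_*=(2+2^{2/5})/(2-2^{2/5})$ and
\[
Q(\nu)=\nu_1^2-\frac{1-\eta^2}{s_*^2-1}(\nu_2^2-\nu_1^2),\qquad \nu\in\R^2,
\]
so that $Q(1,\pm1)=1$ and $Q(1,\pm s_*)=\eta^2$. We consider
\begin{equation}\label{eq:L}
\begin{split}
L={}&|D_x|^2+|D_{x'}|^2+|D_y|^2+(D_z-y_1D_{x'_1})^2+|y'|^2Q(D_{x'})\\
&+y_1q_1(z,D_{x'})+q_0(z,D_{x'}).
\end{split}
\end{equation}
Here $q_0(z,\cdot)$ and $q_1(z,\cdot)$ are real quadratic forms with small smooth
coefficients, to be chosen. The symbol of $L$ is positive definite in the ten
variables which occur. Add a positive function times $|D_{x''}|^2$ so that the
determinant becomes $1$. This defines a metric $g$ on $\mathcal U$ whose volume
is Lebesgue measure, and $-\Delta u=Lu$ if $u$ does not depend on $x''$. We keep
$g$ on $\{|y|,|z|\leq3/4\}$ and extend it smoothly to $M$.

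\subsection{The frequencies}
The frequencies dual to $x'$ are
\begin{equation}\label{eq:n}
\nu_k=n_k(1,(-1)^k),\qquad n_k=\lfloor N_k^{4/5}(k_0/k)^{2B/5}\rfloor ,
\end{equation}
and we put $\mu_k=\nu_{k+1}-\nu_k$. The frequencies dual to $x$ are Gaussian
integers, defined by $\kappa_{k_0}=\lfloor N_{k_0}\rfloor$ and
$\kappa_{k+1}=(1+i)\kappa_k-\beta_k$. Here $\beta_k\in\Z[i]$ is a lattice point
closest to a solution $\beta\in\C$ of
\begin{equation}\label{eq:beta}
|\beta|=N^{9/10},\qquad\Re\big((1+i)\kappa_k\bar\beta\big)=|\beta|^2+|\mu_k|^2 .
\end{equation}
Then $|\kappa_{k+1}|^2=2|\kappa_k|^2+O(N^{9/5})$. By induction
$|\kappa_k|\sim N_k$, and \eqref{eq:beta} is solvable. We set
$E_k=|\kappa_k|^2+|\nu_k|^2+5n_k$.

Within stage $k$ we write $\kappa,\kappa',n,\mu,\beta$ for
$\kappa_k,\kappa_{k+1},n_k,\mu_k,\beta_k$. For $l\in\Z$ let
$\nu(l)=\nu_k+l\mu$, and let $n(l)$ be its first component. For
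$j=(\zeta,\zeta',l)\in\Z[i]^2\times\Z=\Z^5$ define
\[
\Omega_j=|\zeta\kappa+\zeta'\kappa'|^2-(1-l)|\kappa|^2-l|\kappa'|^2+(l^2-l)|\mu|^2 .
\]
The pump, the signal and the idler correspond to the four-element sets
\[
\Lambda_0=\{(i^m,0,0)\},\quad\Lambda_+=\{(0,i^m,1)\},\quad
\Lambda_-=\{(i^m(1+i),-i^m,-1)\} .
\]
We identify the labels $0,+,-$ with $l=0,1,-1$, and we call the elements of these
sets \emph{resonant}.

\begin{lemma}\label{lem:res}
We have $\Omega_j=0$ on $\Lambda_0\cup\Lambda_+$. On $\Lambda_-$, $\Omega_j$ is
a constant of size $O(N)$. If $j$ is not resonant and $|j|\leq N^{1/50}$, then
$|\Omega_j|\geq N^{3/2}$.
\end{lemma}
\begin{proof}
Let $w=(1+i)\kappa\bar\kappa'$. By \eqref{eq:beta}, $|\Im w|\sim N^{19/10}$ and
\[
\Re w=|\kappa'|^2+|\mu|^2+O(N),\qquad
|\kappa'|^2=2|\kappa|^2-|\beta|^2-2|\mu|^2+O(N).
\]
Put $\gamma=(1-i)\zeta\bar\zeta'$ and
\[
c_1=|\zeta|^2-1+l,\qquad c_2=|\zeta'|^2-l+\Re\gamma,\qquad c_3=l^2-l+\Re\gamma .
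\]
Expanding the square gives
\[
\Omega_j=(c_1+2c_2)|\kappa|^2-\Im\gamma\,\Im w-c_2|\beta|^2+(c_3-2c_2)|\mu|^2
+O(N\lb j\rb^2).
\]
The four coefficients are integers of size $O(N^{1/25})$. They multiply
quantities of sizes $N^2$, $N^{19/10}$, $N^{9/5}$ and $N^{8/5+o(1)}$. Hence
$|\Omega_j|<N^{3/2}$ forces them all to vanish, which means
$|\zeta|^2=1-l$, $|\zeta'|^2=l^2$ and $\gamma=l-l^2$. Comparing moduli, we get
$2(1-l)l^2=l^2(1-l)^2$. So $l\in\{0,\pm1\}$, and then $j\in\Lambda_l$. The
assertions on resonant $j$ follow from the two formulas for $\Omega_j$.
\end{proof}

\subsection{Gevrey norms}
For a smooth function on a subset of a Euclidean space or torus, let
\[
|v|_\rho=\sum_{m\geq0}\frac{\rho^m}{m!^2}\max_{|\gamma|=m}\|\partial^\gamma v\|_{L^\infty},
\qquad |v|'_\rho=|v|_\rho-\|v\|_{L^\infty}.
\]
Note that $|v|'_{\lambda\rho}\leq\lambda|v|'_\rho$ for $\lambda\leq1$. We also
consider functions $v(\sigma,z,\vartheta,Y)$, where $\sigma,z$ are real,
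$\vartheta\in\T^5$ (with normalized measure) and $Y\in\R^5$. A \emph{word}
$\Gamma$ of length $|\Gamma|$ is a product of $|\Gamma|$ of the \emph{letters}
$\partial_\sigma,\partial_z,\partial_{\vartheta_i},\partial_{Y_i},Y_i$. We put
\[
\|v\|_\rho=\sum_{m\geq0}\frac{\rho^m}{m!^2}\max_{|\Gamma|=m}
\sup_{\sigma,z}\|\Gamma v\|_{L^2_{\vartheta,Y}} .
\]

\begin{lemma}\label{lem:gev}
Let $\rho>0$ be small and $\rho/2\leq\rho'<\rho$.
\begin{enumerate}
\item We have $|vw|_\rho\leq|v|_\rho|w|_\rho$ and
$\|vw\|_\rho\leq|v|_\rho\|w\|_\rho$.
\item For a letter $\Gamma$,
$\|\Gamma v\|_{\rho'}+|v|_{\rho'}\ls(\rho-\rho')^{-C}\|v\|_\rho$. Similarly,
$|\partial v|_{\rho'}\ls(\rho-\rho')^{-C}|v|_\rho$. Here $C$ is absolute.
\item The part of $v$ with $\vartheta$-frequencies $|j|>H$, measured in
$\|\cdot\|_{\rho/8}$, and the restriction of $v$ to $|Y|>H$, measured in
$|\cdot|_{\rho/8}$, are $O(\rho^{-C}e^{-c\sqrt{\rho H}}\|v\|_\rho)$.
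\item If $|D^m\Psi|\leq K^{m+1}m!^2$ on the range of $v$ and
$|v|_\rho'\leq1/(2K)$, then $|\Psi(v)|_\rho\leq2K$.
\item Let $\mathcal O$ be a harmonic oscillator in $Y$ with frequencies
$\sim1$, minus its lowest eigenvalue. The projection onto its ground state, and
$\mathcal O^{-1}$ on the orthogonal complement, are bounded in $\|\cdot\|_\rho$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:ode}
Let $K\geq2$ and $\varrho\leq1$. Let $c(\sigma,z)$ solve $\partial_zc=\Psi(z,c)$
on an interval $[z_-,z_+]$ of length at most $1$. Assume that $|c|\leq K$, that
$|c(\cdot,z_-)|_\varrho\leq K$, that $|D^m\Psi|\leq K^{m+1}m!^2$ along the
solution, and that the forward propagators of the linearized equation are
bounded by $K$. Then for $\rho\leq K^{-C}\varrho$ we have $|c|_\rho\leq2K$, and
the solution of the linearized equation with source $h$ and zero data at $z_-$
has norm at most $K^C|h|_\rho$.
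\end{lemma}

Both lemmas are proved in Appendix \ref{app}.

\section{Linear and nonlinear analysis of one conversion}\label{sect:zone}
\noindent
Let $\tau_k=2^{-\lfloor B\log_2k\rfloor}\in[k^{-B},2k^{-B})$, and define $A_k$ by
$A_k^\alpha=k^{B+4}$.

A \emph{zone} of stage $k$ is an interval $Z=[z_-,z_+]$ which consists of five
consecutive parts: the left collar, the entrance line, the chamber, the exit
line and the right collar. All parts except the chamber have length $k\tau_k$.
The chamber consists of a plateau between two ramps of length
$k^{-B-2}A_k^{-3}$. The zone carries a velocity $V(z)>0$ with $V^{\pm1}$
moderate. On the plateau $V=A_k^{-2}$. On each side of the chamber $V$ is
constant, equal to $k^3$ or $(k+1)^3$, and on the ramps it is monotone.

Each zone is either a \emph{generator} or a \emph{booster}. It also carries
\emph{delays} $\delta_l(z)$ for $l=0,\pm$. These are moderate nondecreasing
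functions which vanish on the chamber and are constant on the collars. Let
\[
\Theta'=1/V,\qquad\Theta_l=\Theta+\delta_l,\qquad V_l=1/\Theta_l' .
\]
We assume that $V_l\gs k$ outside the chamber, except for $l=+$ on the entrance
line of a generator. Finally, $\omega_l(z)$ are moderate real functions supported
in the chamber. They are chosen in Proposition \ref{prop:ode}, together with the
length of the plateau.

\subsection{Reduction to transport equations}
For $l=0,\pm$ let $m(l)=Q(\nu(l))^{1/2}$, and let $\Omega(l)$ be the value of
$\Omega_j$ on $\Lambda_l$. Since $n_{k+1}/n_k\to2^{2/5}$, the slopes of
$\nu(0),\nu(+),\nu(-)$ are $(-1)^k$ times $1$, $-1$ and $s_*+o(1)$. Hence
$m(l)=n(l)$ for $l=0,+$, and $m(-)/n(-)\to\eta$. As the three slopes are
uniformly distinct, there are unique quadratic forms $q_0^Z,q_1^Z$ with
\begin{equation}\label{eq:q}
\begin{split}
q_1^Z(z,\nu(l))&=n(l)V_l,\\
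q_0^Z(z,\nu(l))&=\tfrac14V_l^2+\omega_l-\Omega(l)+4(n(l)-m(l)),
\end{split}
\end{equation}
for $l=0,\pm$. Since $N/n^2=N^{-3/5+o(1)}$,
\begin{equation}\label{eq:qsmall}
\text{the coefficients of $N^{1/2}q_0^Z$ and $N^{1/2}q_1^Z$ are moderate.}
\end{equation}
In this section $L$ denotes \eqref{eq:L} with these forms.

Put $\Theta_j=\Theta_l$ for $j\in\Lambda_l$, and $\Theta_j=\Theta$ for
non-resonant $j$. A \emph{profile} is a function
$U=\sum_jU_j(\sigma,z,Y)e^{ij\cdot\vartheta}$ whose coefficients are invariant
under $(\zeta,\zeta',l)\mapsto(i\zeta,i\zeta',l)$. All operations below preserve
this symmetry. To a profile we associate the function
\begin{equation}\label{eq:phys}
u^Z=e^{i(\nu_k\cdot x'-E_kt)}\sum_jU_j\big(t-\Theta_j(z),z,n^{1/2}y\big)e^{ij\cdot\vartheta},
\end{equation}
evaluated at
\[
\vartheta=\big(\kappa\cdot x,\ (i\kappa)\cdot x,\ \kappa'\cdot x,\ (i\kappa')\cdot x,\
\mu\cdot x'-(E_{k+1}-E_k)t\big).
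\]
Then $i\partial_t-L$ corresponds to $i\partial_\sigma-\cL$, where $\cL$ acts on
the $j$-th coefficient as
\begin{equation}\label{eq:Lj}
\begin{split}
\Omega_j-5n(l)&+|D_y|^2+(\cD-n(l)y_1)^2+Q(\nu(l))|y'|^2\\
&+y_1q_1^Z(z,\nu(l))+q_0^Z(z,\nu(l)).
\end{split}
\end{equation}
Here $y=n^{-1/2}Y$ and $\cD=D_z-\Theta_j'D_\sigma$. For $j\in\Lambda_l$, by
\eqref{eq:q}, this operator equals
\begin{equation}\label{eq:Lres}
\mathcal O_l-2n(l)y_1X_l+\cD^2+\tfrac14V_l^2+\omega_l,
\end{equation}
where $X_l=\cD-V_l/2$ and
\[
\mathcal O_l=|D_y|^2+n(l)^2y_1^2+m(l)^2|y'|^2-n(l)-4m(l).
\]
Let $g_l(Y)$ be the positive Gaussian ground state of $\mathcal O_l$, normalized
in $L^2(dY)$. The normalized symmetric functions with spectrum in $\Lambda_l$ are
\begin{gather*}
e_0=\cos\vartheta_1+\cos\vartheta_2,\qquad
e_+=(\cos\vartheta_3+\cos\vartheta_4)e^{i\vartheta_5},\\
e_-=\big(\cos(\vartheta_1+\vartheta_2-\vartheta_3)
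+\cos(\vartheta_2-\vartheta_1-\vartheta_4)\big)e^{-i\vartheta_5}.
\end{gather*}
For a profile $U$ and amplitudes $a=(a_0,a_+,a_-)(\sigma,z)$ we define
\begin{gather*}
\pi U=(\lb U,e_lg_l\rb_{L^2_{\vartheta,Y}})_{l=0,\pm},\qquad
J_0a=\sum_la_le_lg_l,\\
Ja=J_0a+\sum_ly_1(X_la_l)e_lg_l .
\end{gather*}

\begin{lemma}\label{lem:transport}
We have $(i\partial_\sigma-\cL)Ja=J_0\cT a+\cK a$, where
\[
(\cT a)_l=iV_l\partial_za_l+\tfrac i2V_l'a_l-\omega_la_l .
\]
Moreover $\pi\cK=0$, and $\cK a$ is a sum of derivatives of the $a_l$ of order at
most $3$, with moderate coefficients, multiplied by $Y_1^me_lg_l$ with $m\leq2$.
\end{lemma}
\begin{proof}
Since $\mathcal O_l(y_1g_l)=2n(l)y_1g_l$, the two terms $\pm2n(l)y_1g_lX_la_l$
cancel when \eqref{eq:Lres} is applied to $(a_l+y_1X_la_l)g_l$. What remains is
\[
-2n(l)y_1^2g_lX_l^2a_l+(\cD^2+\tfrac14V_l^2+\omega_l)(a_l+y_1X_la_l)g_l .
\]
The functions $y_1g_l$ and $(1-2n(l)y_1^2)g_l$ are orthogonal to $g_l$. The claim
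follows from $\cD^2+\frac14V_l^2-X_l^2=\frac12(V_l\cD+\cD V_l)$ and
$V_l\Theta_l'=1$.
\end{proof}

\subsection{The reduced system}
The reduced system is $\cT a=\cN(a):=\pi F(J_0a)$. It is an ordinary differential
equation in $z$, with $\sigma$ as a parameter. We use the variables
$b_l=V_l^{1/2}a_l$. For all solutions considered below, $|b|\ls1$, and
$|b_+|\ls e^{-k^2}$ on the entrance line of a generator. Hence
$|a|\ls k^{-1/2}$ outside the chamber. There $\cN(a)=0$ by \eqref{eq:f}, and $b$
is constant.

In the chamber let $A=V^{-1/2}$ and $ds=A^\alpha dz/V$. The system becomes
\begin{equation}\label{eq:ode}
i\partial_sb_l=A^{-\alpha}\omega_lb_l+\cN^A_l(b),\qquad\cN^A(b)=\pi F_A(J_0b),
\end{equation}
where $F_A(u)=A^{-1-\alpha}F(Au)$. With $F_\infty(u)=|u|^\alpha u$ we have, for
all $A>0$,
\begin{equation}\label{eq:FA}
|DF_A(u)|\ls|u|^\alpha,\qquad|DF_A-DF_\infty|\ls A^{-\alpha}.
\end{equation}
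The system \eqref{eq:ode} is Hamiltonian. By gauge invariance and translation in
$\vartheta_5$, it is invariant under
\begin{equation}\label{eq:sym}
(b_0,b_+,b_-)\mapsto(e^{i\psi}b_0,\ e^{i(\psi+\psi')}b_+,\ e^{i(\psi-\psi')}b_-).
\end{equation}
So it conserves $|b|^2$ and $|b_+|^2-|b_-|^2$.

Let $\iota=e^{-i\pi/4}$. The next lemma says that the idler grows as long as the
relative phase of the three waves is held at a suitable value.

\begin{lemma}\label{lem:gain}
If $\eta$ is small enough, there is $c>0$ with the following property. Let
$r_0\geq1/k$, $|r_-|\leq r_+$ and $\frac1{10}\leq r_0^2+r_+^2\leq10$. Then
\[
\Im\big(\bar\iota\,\cN_-^{A_k}(r_0,\iota r_+,\iota r_-)\big)\geq c\,r_0^2r_+ .
\]
\end{lemma}
\begin{proof}
{\it a)} Let $\lb\cdot\rb$ denote the average over the angles. For real
$v=(v_0,v_+,v_-)$ put
\[
I_A(v)=\Im\big(\bar\iota\lb F_A(v_0e_0+\iota v_+e_++\iota v_-e_-)\bar e_-\rb\big).
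\]
We have to estimate $\int I_{A_k}(r_0g_0,r_+g_+,r_-g_-)g_-\,dY$. Translating
$\vartheta_1$ and $\vartheta_2$ by $\pi$ shows that $I_A$ is even in $v_0$. If
$v_0v_+=0$, then by the symmetries \eqref{eq:sym} the averaged potential energy
does not depend on the phase of the third term. Thus $v_-I_A=0$, and by
continuity
\begin{equation}\label{eq:van}
I_A(v)=0\quad\text{if }v_0v_+=0 .
\end{equation}
By \eqref{eq:FA} and \eqref{eq:van}, $|I_{A_k}-I_\infty|\ls k^{-B-4}|v_+|$. So it
suffices to treat $I=I_\infty$.

{\it b)} For real $t,\rho$ let $\Phi(t,\rho)=\lb F_\infty(u)e^{i\varphi}\rb$, where
$u=t+\rho e^{i\varphi}$. This function is real, even in $t$ and odd in $\rho$.
Using $\lb\partial_\varphi F_\infty(u)\rb=0$ we find
\[
\partial_t\Phi=2\lb\partial_{\bar u}F_\infty(u)\cos\varphi\rb
=\alpha\lb|u|^{\alpha-2}\Re(u^2)\cos\varphi\rb .
\]
At fixed $\Im u$, the derivative of $|u|^{\alpha-2}\Re(u^2)$ with respect to
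$(\Re u)^2$ is at least $\frac\alpha2|u|^{\alpha-2}$. Pairing $\varphi$ with
$\pi-\varphi$, we obtain $\partial_t\Phi\gs t\rho$ for bounded $t,\rho>0$.

Let $e'=\cos\vartheta_3+\cos\vartheta_4$. We average first in $\vartheta_5$, and
use $\bar\iota^2=i$ and evenness in each of the other angles. This gives
\[
I(v_0,v_+,0)=\lb\cos\vartheta_1\cos\vartheta_2\;e'\,\Phi(v_0e_0,v_+e')\rb .
\]
The reflection $\vartheta_2\mapsto\pi-\vartheta_2$ reverses the sign of
$\cos\vartheta_1\cos\vartheta_2$ and subtracts $4\cos\vartheta_1\cos\vartheta_2$
from $e_0^2$. Hence, for bounded $v_0,v_+\geq0$,
\begin{equation}\label{eq:main}
I(v_0,v_+,0)\gs v_0^2v_+ .
\end{equation}

{\it c)} We claim that for $v_+>0$,
\begin{equation}\label{eq:err}
|I(v)-I(v_0,v_+,0)|\ls
\min\big\{v_+|v_-|^\alpha,\ v_0^2v_+^{\alpha/2-1}|v_-|^{\alpha/2}\big\}.
\end{equation}
The first bound follows from \eqref{eq:van}, because $DF_\infty$ is
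$\alpha$-H\"older continuous. For the second we expand to second order in $v_0$.
The terms of order $0$ and $1$ vanish by part a). By homogeneity,
\[
|D^2F_\infty(w+h)-D^2F_\infty(w)|\ls|h|^{\alpha/2}
\big(|w|^{\alpha/2-1}+|w+h|^{\alpha/2-1}\big).
\]
We apply this with $w=te_0+\iota v_+e_+$, $t$ real, and $h=\iota v_-e_-$. Both
$\Im w$ and $\Im(w+h)$ have the form
\[
v_+e'\sin(\vartheta_5-\pi/4)+\lambda\cos(\vartheta_5-\pi/4),
\]
with $\lambda$ independent of $\vartheta_5$. Since $|\sin|^{\alpha/2-1}$ and
$|e'|^{\alpha/2-1}$ are integrable, \eqref{eq:err} follows.

{\it d)} We have $g_-\ls\eta$ everywhere and $g_-\gs\eta$ on the unit ball, with
constants independent of $\eta$. So \eqref{eq:main} contributes
$\gs\eta r_0^2r_+$. The error \eqref{eq:err} contributes
$O(\eta^{1+\alpha/2}r_0^2r_+)$. To see this, use the first bound if
$r_0\geq r_+$. Otherwise use the second, and note that $g_0^2g_+^{\alpha/2-1}$ is
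integrable because $n(+)/n\to2^{2/5}<2$.
\end{proof}

We now fix $\eta$. The functions $\omega_l$ will hold the phases at the values in
Lemma \ref{lem:gain}.

\begin{prop}\label{prop:ode}
Let $\frac14\leq R_0^2\leq4$. Let $R_+=e^{-k^2}$ for a generator, and
$\frac18\leq R_+^2\leq4$ for a booster. One can choose the plateau, the functions
$\omega_l$ and a weight $0<\varpi(z)\ls1$ so that the following holds.
\begin{enumerate}
\item $\int_Zdz/V\ls k^{-2}\tau_k$. The functions $\varpi$ and $\varpi'/\varpi$
are moderate. To the left of the chamber $\varpi=R_+$, and to its right
$\varpi\sim1$.
\item A solution with $(|b_0|,|b_+|,b_-)=(R_0,R_+,0)$ at $z_-$ leaves the chamber
with
\[
|b_0|\ls k^{-1},\qquad|b_+|^2=R_+^2+\tfrac12R_0^2+O(k^{-2}).
\]
\item Suppose that $|b_0|=R_0$, $|b_+|\ls R_+$ and $b_-=0$ at $z_-$. Then
$c=(b_0,b_+/\varpi,b_-/\varpi)$ and the forward propagators of the linearized
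equation for $c$ are bounded by $N^{o(1)}$.
\item On the invariant set $b_\pm=0$, the propagators of the linearized scalar
equation along a solution with $|b_0|\ls1$ are bounded by $k^{O(1)}$.
\end{enumerate}
\end{prop}
\begin{proof}
{\it a)} With $\cN^A$ evaluated at $(r_0,\iota r_+,\iota r_-)$, solve the real
system
\[
\partial_sr_0=\Im\cN_0^A,\qquad\partial_sr_\pm=\Im(\bar\iota\cN^A_\pm),
\]
with initial value $(R_0,R_+,0)$. Define
\[
\omega_0=-A^\alpha\Re\cN_0^A/r_0,\qquad
\omega_\pm=-A^\alpha\Re(\bar\iota\cN_\pm^A)/r_\pm .
\]
Each numerator vanishes with its denominator. For $\omega_0$ this follows from
parity. For $\omega_\pm$ it holds because $\bar\iota\cN^A_\pm$ is purely imaginary
when $r_\pm=0$, as in part b) above. So the quotients are moderate functions of
$(z,r)$, and $(r_0,\iota r_+,\iota r_-)$ solves \eqref{eq:ode}. In particular,
\[
r_+^2=R_+^2+r_-^2,\qquad r_0^2=R_0^2-2r_-^2 .
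\]

The ramps have $s$-length at most $k^{-2}$. By \eqref{eq:FA}, and since
$\cN^A_\pm(b_0,0,0)=0$, we reach the plateau with $|r_-|\ls k^{-2}R_+$. We end the
plateau when $r_0=1/k$. Up to that point $\partial_sr_-\gs r_0^2r_+$ by Lemma
\ref{lem:gain}. Hence $r_0$ falls to $R_0/2$ within $s$-length $O(k^2)$. After
that $\partial_s(r_0^2)\leq-cr_0^2$, so a further length $O(\log k)$ suffices. On
the plateau $dz/V=k^{-B-4}ds$. This proves the bound in (1), and (2) follows by
\eqref{eq:sym}.

Let $\varpi=r_++r_-$. It is comparable to $r_+$ and increasing on the plateau.
The bounded quantities $r_0,\varpi,r_\pm/\varpi$ solve a system with moderate right
hand side. So they are moderate, by the argument for $z$-derivatives in the proof
of Lemma \ref{lem:ode}. It follows that $\varpi'/\varpi$ and $\omega_l$ are
moderate.

{\it b)} The ramps, and the part of the plateau where $\varpi\geq e^{-\sqrt k}$,
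have total $s$-length $O(\sqrt k)$. The quantities $D\cN^A$ and
$\partial_s\varpi/\varpi$ are bounded, and the terms with $\omega_l$ are
skew-symmetric. By Gronwall's inequality these parts contribute a factor
$e^{O(\sqrt k)}=N^{o(1)}$ in (3).

It remains to consider the initial part of the plateau of a generator, where
$\varpi<e^{-\sqrt k}$. Write $b_0=|b_0|e^{i\psi}$ and $b_\perp=(b_+,b_-)$. Taylor
expansion and \eqref{eq:sym} give
\[
\cN_0^A=h_0b_0+O(k^{O(1)}|b_\perp|^2),\quad
\cN^A_\pm=h_\pm b_\pm+\lambda e^{2i\psi}\bar b_\mp+O(k^{O(1)}|b_\perp|^2).
\]
Here $h_l$ and $\lambda$ are real moderate functions of $|b_0|$, and the
expansions may be differentiated. By Lemma \ref{lem:gain},
$\lambda_0=\lambda(R_0)>0$.

Let $\epsilon$ denote any quantity of size $k^{O(1)}e^{-\sqrt k}$. Then
$\partial_s\varpi=(\lambda_0+\epsilon)\varpi$. As long as $|b_\perp|\ls\varpi$,
conservation gives $|b_0|=R_0+\epsilon$, and therefore
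$\partial_s|b_\perp|\leq(\lambda_0+\epsilon)|b_\perp|$. Since the $s$-length is
$O(k^2)$, a continuity argument shows that $|b_\perp|\ls\varpi$ throughout.

Write a solution of the linearized equation for $c$ as
$(e^{i\psi}(v_1+iv_2),v_3)$, with $v_1,v_2\in\R$ and $v_3\in\C^2$. The rate
$\lambda_0$ is cancelled by the weight, and we obtain
\begin{gather*}
\partial_s|v_1|\leq\epsilon|v|,\qquad
\partial_s|v_2|\leq k^{O(1)}|v_1|+\epsilon|v|,\\
\partial_s|v_3|\leq k^{O(1)}(|v_1|+|v_2|)+\epsilon|v| .
\end{gather*}
This system is triangular up to $\epsilon$, so its propagators are $k^{O(1)}$. This
proves (3). Part (4) holds because the scalar equation only rotates $b_0$, at a
rate which is a moderate function of $z$ and $|b_0|^2$.
\end{proof}

\subsection{Exponentially accurate profiles}
Let $\Pi$ be the average in $\vartheta_5$. We use the weighted norms
\[
\|U\|_\rho^*=\|\Pi U\|_\rho+\|\varpi^{-1}(1-\Pi)U\|_\rho,\qquad
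|a|^*_\rho=|(a_0,a_+/\varpi,a_-/\varpi)|_\rho ,
\]
and we define $|U|^*_\rho$ in the same way as $\|U\|^*_\rho$.

\begin{prop}\label{prop:prof}
Let $\theta$ be a sufficiently small absolute constant. Let $Z$ be as in
Proposition \ref{prop:ode}, and let $p_0,p_+\in C_c^\infty(\R)$. Assume that
$p_0$ is constant, of modulus $R_0$, on an open interval
$\Sigma_1\supset\supp p_+$. Put $\Sigma_2=\R\setminus\supp p_+$. Assume that for
$i=1,2$,
\[
|p_0|_{\varrho_i}+|p_+/R_+|_{\varrho_i}\ls1\ \text{ on }\Sigma_i,\qquad
N^{-4\theta}\leq\varrho_i\leq N^{-\theta}.
\]
Let $a^0$ solve the reduced system with $b=(p_0,p_+,0)$ at $z_-$. Then there is a
profile $U=Ja+W$ on $\R\times Z$, with $\pi W=0$ and $a=a^0$ at $z_-$, which has
the following properties.
\begin{enumerate}
\item On $\Sigma_i\times Z$, with $\rho=N^{-\theta}\varrho_i$ and
$b_l=V_l^{1/2}a_l$,
\begin{gather*}
|b|_\rho\ls1,\qquad|a^0|^*_\rho\leq N^{o(1)},\qquad
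|a-a^0|^*_\rho+n^{3/4}\|W\|^*_\rho\leq N^{-1/10},\\
\|(i\partial_\sigma-\cL)U-F(U)\|_\rho\leq\exp(-N^{\theta/2}).
\end{gather*}
\item On an open $\sigma$-interval where $p_0$ and $p_+$ are constant, $U$ does not
depend on $\sigma$. If they both vanish there, so does $U$. On $\Sigma_2$ we have
$U=\Pi U$.
\item Outside the chamber $F(U)=0$, and only resonant modes are present. To the
left of the chamber the modes in $\Lambda_-$ vanish.
\end{enumerate}
\end{prop}
\begin{proof}
{\it a)} Split $\cL=\cL'+\cL''$, where $\cL'=\mathcal O_l$ on $\Lambda_l$ and
$\cL'=\Omega_j$ on the other modes. Let $\cG$ be $\mathcal O_l^{-1}$, composed with
the projection onto $g_l^\perp$, on $\Lambda_l$. On non-resonant modes let
$\cG=\Omega_j^{-1}$ if $|j|\leq N^{1/50}$, and $\cG=0$ otherwise. Starting from
$a^0$ and $W^0=0$, we put $U^m=Ja^m+W^m$ and define
\begin{equation}\label{eq:it}
\begin{split}
W^{m+1}&=\cG\big(\cK a^m+(i\partial_\sigma-\cL'')W^m-F(U^m)\big),\\
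(\cT-D\cN(a^0))(a^{m+1}-a^0)&=\pi\cL''W^m+S^m,
\end{split}
\end{equation}
where $a^{m+1}=a^0$ at $z_-$ and
\[
S^m=\pi F(U^m)-\cN(a^0)-D\cN(a^0)(a^m-a^0).
\]
We take $U=U^{m_*}$ with $m_*=\lceil N^\theta\rceil$.

Every operation in \eqref{eq:it} is local in $\sigma$ and commutes with
translations of the data in $\sigma$. The condition $U=\Pi U$ is preserved. This
gives (2), and it allows us to estimate on each $\Sigma_i$ separately. On
$\Sigma_2$ only the scalar equation for $a_0$ occurs.

{\it b)} The vector field for $c$ has Gevrey bounds $N^{o(1)}$ along the solution,
because $\cN_\pm$ vanishes at $b_\perp=0$. We apply Lemma \ref{lem:ode}, using
Proposition \ref{prop:ode} (3) and (4). At all radii up to
$N^{-\theta/2}\varrho_i$, both $a^0$ and the solution operator of the second
equation in \eqref{eq:it} have weighted norm $N^{o(1)}$. At radii up to $32\rho$
it follows that
\begin{equation}\label{eq:small}
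|b^0|'+|J_0a^0|'\leq N^{-\theta/3}.
\end{equation}

We say that an operator has \emph{size} $\Xi$ if it is bounded from radius $\rho_1$
to radius $\rho_2<\rho_1$, in the weighted norms, by
$\Xi N^{o(1)}(\rho_1-\rho_2)^{-C}$. The weight only changes $\partial_z$ by the
moderate function $\varpi'/\varpi$. From Lemmas \ref{lem:res}, \ref{lem:gev} and
\ref{lem:transport} we obtain the following sizes:
\begin{equation}\label{eq:sizes}
\begin{array}{c|c|c|c|c}
J_0,\ \cK&J-J_0&\cG&\cG(i\partial_\sigma-\cL'')&\pi\cL''\\ \hline
1&n^{-1/2}&n^{-1}&n^{-1/2}&n^{1/2}
\end{array}
\end{equation}
Indeed, $\cL''$ has size $n^{1/2}$ on resonant modes by \eqref{eq:Lres}. On the
other modes it has size $N$ by \eqref{eq:q} and \eqref{eq:Lj}, where $l$ acts as
$D_{\vartheta_5}$, and there $\cG$ has size $N^{-3/2}$.

{\it c)} Let $\mathbf X^m=(a^m-a^0,n^{3/4}W^m)$. We decrease the radius from
$32\rho$ to $16\rho$ in $m_*+1$ equal steps. Each application of
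\eqref{eq:sizes} or of Lemma \ref{lem:gev} (2) then costs a factor $N^{C\theta}$.

Suppose that the iterates up to $\mathbf X^m$ have norm at most $N^{-1/10}$. Then
they satisfy $|U^m-J_0a^0|^*\leq N^{C\theta-1/10}$. For $\Psi=DF$ or $D^2F$ we write
\[
\Psi(U)=\Psi(\Pi U)+\int_0^1D\Psi\big(\Pi U+t(1-\Pi)U\big)\,dt\ (1-\Pi)U .
\]
By \eqref{eq:small} and Lemma \ref{lem:gev} (4), $|\Psi(U)|^*\leq N^{o(1)}$ on the
convex hull of $0$, $J_0a^0$ and these iterates. The product estimates in Lemma
\ref{lem:gev} (1) hold for the weighted norms, up to a constant.

Therefore $F(U^m)$ is bounded and Lipschitz in $\mathbf X^m$ with constant
$N^{C\theta}$. By Taylor's formula, $S^m$ is Lipschitz in $\mathbf X^m$ with
constant $N^{C\theta-1/10}$, and $|S^0|^*\leq N^{C\theta}n^{-1/2}$. Since
$n^{-1/4}=N^{-1/5+o(1)}$, we conclude from \eqref{eq:sizes} that, at successive
radii,
\[
\|\mathbf X^1\|\leq N^{C\theta-1/5},\qquad
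\|\mathbf X^{m+1}-\mathbf X^m\|\leq N^{C\theta-1/10}\|\mathbf X^m-\mathbf X^{m-1}\| .
\]
For small $\theta$ this closes the induction, and
$\|\mathbf X^{m_*+1}-\mathbf X^{m_*}\|\leq2^{-m_*}$.

{\it d)} By Lemma \ref{lem:transport}, $(i\partial_\sigma-\cL)U-F(U)$ equals
\[
J_0(\cT-D\cN(a^0))(a^{m_*}-a^{m_*+1})+\cL'(W^{m_*+1}-W^{m_*})
\]
minus the part of $F(U)$ with $|j|>N^{1/50}$. The last term is estimated by Lemma
\ref{lem:gev} (3). This proves (1).

Outside the chamber all iterates are $O(k^{-1/2})$, so $F(U^m)=0$ there. The first
equation in \eqref{eq:it} is local in $z$, and the second is solved from left to
right. Part (3) follows by induction.
\end{proof}

From now on $\theta$ is fixed.

\section{The approximate cascade}\label{sect:casc}
\noindent
A single conversion does not change the duration of a pulse. To bring all the
energy to infinite frequency at one instant, we therefore have to compress the
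pulse from time to time.

We call $k$ a \emph{halving stage} if $\tau_{k+1}=\tau_k/2$. In all other stages
$\tau_{k+1}=\tau_k$. Every stage has a generator, and in a halving stage it is
followed by a booster. There the generator converts only the first half of the
pump. The resulting signal is delayed, and in the booster it absorbs the second
half.

\subsection{Construction of the zones}
Let $h_k=k^{-2}\tau_k$, and let $I_{k_0}$ be a closed interval of length
$\tau_{k_0}$. In a halving stage let $I_k'$ be the right half of $I_k$, and
$\ell_k=|I_k|/2$. Otherwise let $I_k'=I_k$ and $\ell_k=0$. We obtain $I_{k+1}$ by
removing a piece of length $2h_k$ from each end of $I'_k$. After a translation,
$\bigcap_kI_k=\{0\}$. Then
\begin{equation}\label{eq:I}
|I_k|=(1-O(k_0^{-1}))\tau_k,\qquad I_k\subset[-\tau_k,C\tau_k/k].
\end{equation}
Let $0\leq\chi_k\leq1$ be moderate, equal to $1$ on $I_{k+1}$ and supported within
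distance $h_k$ of it.

The zones are placed from left to right, and consecutive zones share a collar, on
which their velocities $V$ agree. The delays change only as follows.
\begin{itemize}
\item On the entrance line, $\delta_+$ rises to $0$. It starts from $-1$ in a
generator, and from $-\ell_k$ in a booster.
\item On every exit line, $\delta_-$ rises from $0$ to $2\tau_k$. In the last zone
of each stage, so does $\delta_0$.
\item On the entrance line of the very first zone, $\delta_0$ rises from
$-8k_0^{-B}$ to $0$.
\end{itemize}
The lines have length $k\tau_k$, so our assumptions on $V_l$ can be satisfied.

We construct the profiles inductively. The input of stage $k$ is a function $p^k$
such that
\begin{equation}\label{eq:ind}
\begin{gathered}
p^k\text{ is constant on }I_k,\text{ with }P_k:=|p^k|^2\in[\tfrac13,3]\text{ there},\\
\supp p^k\text{ lies within distance $3h_k$ of }I_k,\qquad|p^k|_{N^{-3\theta}}\ls1 .
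\end{gathered}
\end{equation}
We start with a moderate cutoff function $p^{k_0}$ with $P_{k_0}=1$. For any zone,
let $b^{\rm out}$ be the value of $b$ at the left endpoint of its right collar.

For the generator we apply Propositions \ref{prop:ode} and \ref{prop:prof} with
\[
p_0=p^k,\quad p_+=e^{-k^2}\chi_k(\cdot+\ell_k),\quad\Sigma_1=\operatorname{int}I_k,
\quad(\varrho_1,\varrho_2)=(N^{-\theta},N^{-3\theta}).
\]
For the booster, if there is one, we use the output of the generator:
\[
p_0=b_0^{\rm out},\quad p_+=b_+^{\rm out}(\cdot-\ell_k),\quad
\Sigma_1=\operatorname{int}I'_k,\quad(\varrho_1,\varrho_2)=(N^{-2\theta},N^{-4\theta}).
\]
In this case the seed is supported in the left half of $I_k$. By Proposition
\ref{prop:prof}, $p_0$ is constant on $I_k'$, with $R_0^2=P_k+O(k^{-2})$. Also
$p_+$ is supported in $\supp\chi_k$ and constant on $I_{k+1}$. We take $R_+$ to be
its modulus there, so that $R_+^2=P_k/2+O(k^{-2})$.

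Finally, with the output of the last zone of the stage, we put
\[
p^{k+1}=(n_{k+1}/n_k)^{5/4}\,b_+^{\rm out}.
\]
The factor accounts for the change of the variable $Y$: the signal of stage $k$
is the pump of stage $k+1$. The function $p^{k+1}$ is supported in $\supp\chi_k$
and constant on $I_{k+1}$. By Proposition \ref{prop:ode} (2) and \eqref{eq:n},
\[
P_{k+1}\,\tau_{k+1}(k+1)^B=P_k\,\tau_kk^B\,(1+O(k^{-2})).
\]
Since $1\leq\tau_kk^B<2$, this keeps $P_k$ in $[\frac13,3]$.

The Gevrey bound for $p^{k+1}$ uses only the estimates on the sets $\Sigma_1$,
where the incoming pump is constant. Thus $p^{k+1}$ depends on $p^k$ only through
one complex number, and the constants in \eqref{eq:ind} do not accumulate. This
closes the induction.

\subsection{Gluing}
The zones have total length $O(k_0^{2-B})$, and they accumulate at a point
$z_\infty$. We place them in $(-1/2,1/2)$ and normalize $\Theta(z_\infty)=0$. By
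Proposition \ref{prop:ode} (1), on the zones of stage $k$,
\begin{equation}\label{eq:Theta}
-C\tau_k/k\leq\Theta\leq0 .
\end{equation}
Let $\psi_Z(z)$ be moderate functions, supported in $Z$ and equal to $1$ off its
collars, which add up to $1$ on each shared collar. Let $\psi(y)$ be a fixed
cutoff of Gevrey class $2$, supported in $|y|\leq1/2$ and equal to $1$ for
$|y|\leq1/4$. Define
\begin{equation}\label{eq:glue}
q_i=\sum_Z\psi_Zq_i^Z,\qquad u^a=\psi(y)\sum_Z\psi_Zu^Z,\qquad t_k=-4k^{-B}.
\end{equation}
By \eqref{eq:qsmall} the series for $q_i$ converge in $C^\infty$, and their sums
tend to $0$ in $C^\infty$ as $k_0\to\infty$. Let $g$ be the corresponding metric,
and put $R=i\partial_tu^a+\Delta u^a-F(u^a)$.

\begin{prop}\label{prop:app}
Let $\eps_k=\exp(-N_k^{\theta/4})$. The following holds for $t_{k_0}\leq t\leq0$,
with Gevrey norms taken in the space variables.
\begin{enumerate}
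\item Over the zones of stage $k$ we have $|u^a|\ls A_k$,
$|u^a(t)|_{N^{-3}}\leq N$ and $|R(t)|_{N^{-3}}\leq\eps_k$.
\item If $k>k_0$ and $t\leq t_k$, then $|u^a(t)|_{N^{-3}}\leq Ne^{-k^2}$ over these
zones. In particular, $u^a$ is smooth on $M$ for $t<0$.
\item We have $\|u^a(t_{k_0})\|_{L^\infty}\ls k_0^{-1/2}$ and
\[
\|\nabla u^a(t_{k_0})\|_{L^2}^2\sim\|u^a(t_{k_0})\|_{H^1}^2\sim k_0^{-B},\qquad
\|u^a(0)\|_{H^1}^2\ls k_0^{-B-1}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
{\it a)} The profiles of stage $k$ are supported in
$-\frac32\tau_k\leq\sigma\leq C\tau_k/k$, and the mode $j$ is seen at the time
$t=\sigma+\Theta_j(z)$. By \eqref{eq:Theta}, a wave which is delayed by $2\tau_k$ on
an exit line reaches the right collar only at positive times. The seeds and the
first pump cross their left collars before the time $t_{k_0}$.

Hence, for $t_{k_0}\leq t\leq0$, the only waves present on a collar are those which
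are handed from one zone to the next. For these waves both zones prescribe the
same values in \eqref{eq:q}. So the operator $L$ of Section \ref{sect:zone} agrees
with $-\Delta$ on each $u^Z$. In the same way, if $k>k_0$ and $t\leq t_k$, the
zones of stage $k$ contain nothing but the seed, and it lies to the left of the
chamber of the generator. There $\varpi=e^{-k^2}$.

{\it b)} In the chamber all $\Theta_j$ coincide, so $F(u^Z)$ is the function
associated with $F(U)$. Outside the chamber $u^Z$ is a sum of three waves of size
$O(k^{-1/2})$, so $F(u^Z)=0=F(U)$. Thus the error of $u^Z$ is the function
associated with the error of $U$.

The substitution \eqref{eq:phys} costs at most $N^{1+C\theta}$ per space
derivative. By Lemma \ref{lem:gev} (2) and (4), the bounds of Proposition
\ref{prop:prof} give the bounds in (1) and (2) for each $u^Z$, with room to spare.
By Lemma \ref{lem:gev} (3), the cutoff $\psi(y)$ produces a negligible error.

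It remains to estimate the commutators with $\psi_Z$. Consider a wave which is
handed from $Z$ to the next zone. On the shared collar, after the shift in
$\sigma$ and the rescaling in $Y$, its two profiles solve the same linear equation
with errors $O(\exp(-N^{\theta/2}))$. Their amplitudes agree at the left endpoint.
Up to errors of this size times $N^C$, their difference $Ja+W$ therefore solves
\[
\cT a=\pi\cL''W,\qquad W=\cG\big(\cK a+(i\partial_\sigma-\cL'')W\big),
\]
with $a=0$ at the left endpoint. By \eqref{eq:sizes}, each step in the radius gains
a factor $N^{C\theta-1/5}\leq1/2$ for $(a,n^{3/4}W)$. After $m_*$ steps, the
difference is at most $\exp(-N^{\theta/3})$ at radius $N^{-6\theta}$. Since $F$
vanishes on the collars, this proves (1) and (2).

{\it c)} The pump and the signal have $x$-frequencies of size $N$, and the idler
has $x$-frequency $O(N^{9/10})$. Derivatives in $x',y,z$ cost at most
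$N^{4/5+C\theta}$, and $U-J_0a=O(n^{-1/2}N^{C\theta})$. Hence the square of the
$H^1$ norm of $u^Z(t)$ over $Z$, and that of the $L^2$ norm of its gradient, are
comparable to
\begin{equation}\label{eq:en}
N^2n^{-5/2}\Big(\sum_{l=0,+}\int_Z|b_l(t-\Theta_l(z),z)|^2\,d\Theta_l(z)+O(N^{-1/10})\Big).
\end{equation}
By \eqref{eq:n}, $N^2n^{-5/2}\sim k_0^{-B}/\tau_k$. At the time $t_{k_0}$ the whole
first pump lies on its entrance line, and the only other waves are the seeds. This
gives the assertions on $u^a(t_{k_0})$.

Now let $t=0$, and split $d\Theta_l=d\Theta+d\delta_l$. Apart from the seeds, there
are three contributions to the sum in \eqref{eq:en}.
\begin{itemize}
\item The measure $d\Theta$ contributes $O(k^{-2}\tau_k)$, by Proposition
\ref{prop:ode} (1).
\item The pump on the last exit line contributes at most
$\int|b_0^{\rm out}|^2d\sigma$, up to an error $O(N^{-1/20})$. This is
$O(k^{-2}\tau_k)$. Indeed, $|b_0^{\rm out}|\ls1/k$ on
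$I_{k+1}\cup(I_{k+1}-\ell_k)$, and the rest of the support has measure $O(h_k)$.
\item The signal on the entrance line of a booster, and the first pump on its
entrance line, are evaluated at $\sigma=-\Theta_l\geq0$. By \eqref{eq:I} they
contribute $O(\tau_k/k)$.
\end{itemize}
The halving stages grow geometrically. So the sum of \eqref{eq:en} over all zones
is $O(k_0^{-B-1})$.
\end{proof}

\section{The main result}\label{sect:main}
\noindent
We now state Theorem \ref{thm:main} in its precise form.

\begin{theorem}\label{thm:tech}
Let $M$, $\alpha$ and $F$ be as in Theorem \ref{thm:main}. There is a smooth metric
$g$ on $M$ with the following property. For every $\eps\in(0,1)$ there are
$T\in(0,\eps)$ and a solution $u\in C^\infty([0,T)\times M)$ of \eqref{eq:nls} such
that:
\begin{enumerate}
\item {\it (Small data)} $\|\phi\|_{H^1}+\|\phi\|_{L^\infty}<\eps$.
\item {\it (Loss of energy)} As $t\uparrow T$, $u(t)$ converges weakly in $H^1(M)$
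to a function $u_T$, and $\mathbf e(u_T)<\eps\,\mathbf e(\phi)$.
\item {\it (Blow-up)} For every $s>1$, $\|u(t)\|_{H^s}\to\infty$ as $t\uparrow T$.
Every solution in $L^\infty((0,T);H^1(M))$ with data $\phi$ coincides with $u$, and
there is no solution in $C([0,T];H^1(M))$.
\end{enumerate}
\end{theorem}

The error $R$ over an early zone does not tend to $0$ as $t\to0$. We first correct
this by a local iteration near $t=0$.

\begin{lemma}\label{lem:flat}
Let $B$ be large enough. For every $k\geq k_0$ there is a smooth function $u_k$ on
$[t_k,t_{k+1}]\times M$, with $u_{k_0}=u^a$, such that for all $m$
\begin{gather*}
\|u_k(t)-u^a(t)\|_{C^m}\leq C_m|t|,\\
\|i\partial_tu_k+\Delta u_k-F(u_k)\|_{H^m}+\|(u_k-u_{k+1})(t_{k+1})\|_{H^m}
\leq C_me^{-k^5}.
\end{gather*}
\end{lemma}
\begin{proof}
Let $j(k)$ be the least integer $j$ with $N_j^{\theta/4}\geq k^6$. Then
$\eps_{j(k)}\leq e^{-k^6}$ and $N_{j(k+1)}\ls k^{24/\theta}$. If $j(k)\leq k_0$ we
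take $u_k=u^a$. This includes the case $k=k_0$.

In general, define $w_0=0$ and
\[
w_{\nu+1}(t)=-i\int_0^t\big(Lw_\nu+F(u^a+w_\nu)-F(u^a)-R\big)\,dt'.
\]
The error of $u^a+w_\nu$ is $i\partial_t(w_\nu-w_{\nu+1})$. The iteration is local
in space, so we can estimate it over each zone separately.

Consider a zone of stage $j\leq j(k+1)$, and let $t_k\leq t\leq0$. We decrease the
radius from $N_j^{-5}$ to $N_j^{-5}/2$ in $2k^6$ equal steps. At these radii
$|u^a|'\leq N_j^{-1}$. By Lemma \ref{lem:gev}, each step multiplies the difference
of consecutive iterates by at most $|t_k|(N_jk)^C$, with $C$ absolute. We fix $B$,
depending only on $\theta$, so that this is at most $1/2$. Then
\[
|w_{\nu+1}(t)-w_\nu(t)|_{N_j^{-5}/2}\leq2^{-\nu}|t|\eps_j\qquad(\nu<2k^6).
\]
For $\nu\geq1$, the time derivatives of these differences are bounded in each $C^m$
by $2^{-\nu}$ times a power of $k$.

Put $u_k=u^a+\tilde\psi_k(z)w_{k^6}$. Here $\tilde\psi_k$ equals $1$ to the left of
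the first entrance line of stage $j(k)$ and $0$ to its right, and it is moderate.
Over the stages before $j(k)$, the error and the jump at $t_{k+1}$ are bounded by
$2^{-k^6}$ times a power of $k$. Over a stage $j\geq j(k)$ they are
$O(N_j^{C_m}\eps_j)$. Summation in $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tech}]
We use the classical fact that \eqref{eq:nls} is locally well-posed in $H^m(M)$ for
$m>d/2$, with a time of existence depending on the $H^m$ norm, and that higher
regularity persists.

{\it a)} Choose a rapidly increasing sequence of values of $k_0$. Place the
corresponding cascades in disjoint subintervals of $(-1/2,1/2)$, and add up their
forms $q_i$. The sums converge in $C^\infty$ and define one smooth metric $g$. The
approximate solutions of a cascade are supported over its own interval, so the
other cascades do not affect them. We now fix one cascade, with $k_0$ large in
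terms of $\eps$.

{\it b)} For $K\geq k_0$ let $v_K$ be the solution of the equation in
\eqref{eq:nls} with $v_K(t_{K+1})=u_K(t_{K+1})$. We follow it backwards in time. Let
$m>d/2$ be even. On $[t_k,t_{k+1}]$, Proposition \ref{prop:app} and Lemma
\ref{lem:flat} give
\[
\|DF(u_k)\|_{L^\infty}\ls k^{B+4},\qquad
\|\partial^\gamma DF(u_k)\|_{L^\infty}\leq C_\gamma N_k^{5|\gamma|}\quad(|\gamma|\geq1).
\]
We estimate $w=v_K-u_k$ in the norm
\[
\|w\|_{m,k}=\|(1-N_k^{-10}\Delta)^{m/2}w\|_{L^2},
\]
which is preserved by the linear flow. In this norm, multiplication by $DF(u_k)$ is
bounded by $C_mk^{B+4}$. If $\|w\|_{H^m}\leq1$, the quadratic remainder in
$F(u_k+w)-F(u_k)$ is at most $N_k^{C_m}\|w\|_{m,k}^2$. Hence, as long as
$\|w\|_{m,k}\leq e^{-k^2}$ and $k$ is large in terms of $m$,
\[
\Big|\frac d{dt}\|w\|_{m,k}\Big|\leq C_mk^{B+4}\|w\|_{m,k}+C_me^{-k^5}.
\]

We have $t_{k+1}-t_k\ls k^{-B-1}$, and the norms for consecutive $k$ are uniformly
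equivalent. So the $k$-th interval amplifies $w$ by at most $e^{C_mk^3}$. Including
the jumps, a continuity argument yields
\begin{equation}\label{eq:close}
\|v_K-u_k\|_{H^m}\leq N_k^{5m}\sum_{j\geq k}e^{C_mj^4-j^5}\leq e^{-k^5/2}
\quad\text{on }[t_k,t_{k+1}],
\end{equation}
for $\max\{k_0,k(m)\}\leq k\leq K$. Here $k(m)$ does not depend on $k_0$ or $K$.

Fix an even $m_0>d/2+1$ and take $k_0\geq k(m_0)$. Then all $v_K$ exist down to the
time $t_{k_0}$. By the Arzel\`a--Ascoli theorem, a subsequence converges in
$C_{\rm loc}([t_{k_0},0);H^{m_0-1})$ to a solution $u$. The limit satisfies
\eqref{eq:close}. For each $m$ it belongs to $H^m$ at times close to $0$, so it is
smooth on $[t_{k_0},0)\times M$ by persistence of regularity.

{\it c)} Put $\phi=u(t_{k_0})$ and $T=4k_0^{-B}$. By \eqref{eq:close} and
Proposition \ref{prop:app} (3), part (1) holds and $\mathbf e(\phi)\gs k_0^{-B}$.

By \eqref{eq:close} and Lemma \ref{lem:flat}, $u(t)-u^a(t)\to0$ in $L^2$ as
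$t\uparrow0$. The $L^2$ norms of $u^a(t)$ over the zones are summable, uniformly in
$t$. So $u(t)\to u_T:=u^a(0)$ in $L^2$, and by the conservation laws also weakly in
$H^1$. By Sobolev's inequality and Proposition \ref{prop:app} (3),
\[
\mathbf e(u_T)\ls\|u_T\|_{H^1}^2+\|u_T\|_{H^1}^{2+\alpha}\ls k_0^{-B-1}
\ls k_0^{-1}\mathbf e(\phi).
\]
After a translation in time, this is part (2).

{\it d)} The energy is continuous on $H^1(M)$. By part (2), there is no sequence of
times tending to $T$ along which $u$ converges strongly in $H^1$. Since $H^s$ embeds
compactly in $H^1$, it follows that $\|u(t)\|_{H^s}\to\infty$ for $s>1$.

Finally, let $v\in L^\infty((0,T);H^1)$ be a solution with data $\phi$, and let
$w=v-u$. Then $\partial_tw\in L^\infty((0,T);H^{-1})$. As $\alpha\leq1$, the function
$u\mapsto f(|u|^2)$ is globally Lipschitz, and
\[
\frac d{dt}\|w\|_{L^2}^2=2\int_M\big(f(|v|^2)-f(|u|^2)\big)\Im(u\bar w)\,dx
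\ls\|u\|_{L^\infty}\|w\|_{L^2}^2 .
\]
Hence $v=u$ on $[0,T)$, and $v$ is not continuous in $H^1$ at $T$.
\end{proof}

\appendix
\section{Proofs of Lemmas \ref{lem:gev} and \ref{lem:ode}}\label{app}
\noindent
The arguments are standard majorant estimates. We write $M_m(v)$ for the maximum
which multiplies $\rho^m/m!^2$ in the norm under consideration.

\begin{proof}[Proof of Lemma \ref{lem:gev}]
Part (1) follows from Leibniz' rule, with the letters $Y_i$ assigned to $w$, and from
$\binom mi m!^{-2}\leq i!^{-2}(m-i)!^{-2}$. Part (2) follows from
$(m+1)^2(\rho'/\rho)^m\ls\rho^2(\rho-\rho')^{-2}$ and Sobolev's embedding in
$(\vartheta,Y)$.

For a word of length $m$, the inequality $(m+i)!\leq2^{m+i}m!\,i!$ gives
\[
\|\Gamma v\|_{\rho/4}\leq(4/\rho)^mm!^2\|v\|_\rho .
\]
We apply this with the letters $\partial_{\vartheta_i}$ or $Y_i$. The two quantities
in (3) are then $\ls\rho^{-C}(C/(\rho H))^mm!^2\|v\|_\rho$, and we choose
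$m\sim c\sqrt{\rho H}$.

For (4), Fa\`a di Bruno's formula gives, for $m\geq1$,
\[
M_m(\Psi(v))\leq\sum_{p\geq1}K^{p+1}p!\sum_{\substack{m_1+\dots+m_p=m\\ m_i\geq1}}
\frac{m!}{m_1!\cdots m_p!}\prod_{i=1}^pM_{m_i}(v).
\]
Since $p!\,m_1!\cdots m_p!\leq m!$, we obtain
\begin{equation}\label{eq:fdb}
|\Psi(v)|'_\rho\leq K\sum_{p\geq1}(K|v|'_\rho)^p .
\end{equation}
The same bound holds for the sums truncated at any order.

In (5) the ground state has bounded norm for small $\rho$, so the projection is
bounded. Let $\mathcal Ow=v$, with $v$ and $w$ orthogonal to the ground state. We use
the elliptic estimate $\|\Gamma h\|\ls\|\mathcal Oh\|+\|h\|$ in $L^2$, for words
$\Gamma$ in $Y,\partial_Y$ of length at most $2$. The commutator of $\mathcal O$ with
one of these letters is a multiple of another one, and the remaining letters commute
with $\mathcal O$. Hence
\[
M_m(w)\ls M_m(v)+M_{m-1}(v)+M_{m-2}(v)+mM_{m-2}(w).
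\]
We multiply by $\rho^m/m!^2$ and sum up to a finite order. For small $\rho$ the last
term can be absorbed.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ode}]
Let $S_m$ be the sum defining $|c|'_\rho$, truncated at order $m$ and restricted to
$\sigma$-derivatives. The function $\partial_\sigma^mc$ solves the linearized
equation. Its source consists of the terms with $p\geq2$ in Fa\`a di Bruno's formula,
and these involve only derivatives of order less than $m$. By \eqref{eq:fdb}, if
$KS_{m-1}\leq1/2$, then
\[
S_m\leq K^2\rho/\varrho+2K^4S_{m-1}^2 .
\]
By induction $S_m\leq2K^2\rho/\varrho$ for all $m$.

Let $\tilde S_m$ be the truncated sum with all derivatives. A derivative of $c$ of
order $m$ which contains $\partial_z$ is a derivative of $\Psi(z,c)$ of order $m-1$.
So $\tilde S_m\leq S_m+2K\rho$, provided that $K(\tilde S_{m-1}+\rho)\leq1/2$. By
induction $|c|'_\rho\leq4K^2\rho/\varrho$.

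By \eqref{eq:fdb}, the coefficient $\mathcal A=D_c\Psi(z,c)$ now satisfies
$|\mathcal A|'_\rho\leq1/(2K)$ if $C$ is large. Let $\partial_zv=\mathcal Av+h$ with
zero data. We differentiate in $\sigma$, and absorb the terms in which a derivative
falls on $\mathcal A$. This bounds the part of $|v|_\rho$ without $z$-derivatives by
$2K|h|_\rho$. By the equation, the remaining part is at most
$\rho(2K|v|_\rho+|h|_\rho)$. Applying both bounds to truncated sums proves the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW} J.~Bourgain and W.~Wang, \emph{Construction of blowup solutions for the
nonlinear Schr\"odinger equation with critical nonlinearity}, Ann. Scuola Norm. Sup.
Pisa \textbf{25} (1997), 197--215.

\bibitem{BCGS} K.~Buck, A.~Carballeira, J.~G\'omez-Serrano and J.~Shi, \emph{Blow-up
for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions
three, four and five}, arXiv:2609.23685.

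\bibitem{BGT02} N.~Burq, P.~G\'erard and N.~Tzvetkov, \emph{An instability property of
the nonlinear Schr\"odinger equation on $S^d$}, Math. Res. Lett. \textbf{9} (2002),
323--335.

\bibitem{BGT04} N.~Burq, P.~G\'erard and N.~Tzvetkov, \emph{Strichartz inequalities
and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math.
\textbf{126} (2004), 569--605.

\bibitem{BGT05} N.~Burq, P.~G\'erard and N.~Tzvetkov, \emph{Multilinear eigenfunction
estimates and global existence for the three dimensional nonlinear Schr\"odinger
equations}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005), 255--301.

\bibitem{CGSS} G.~Cao-Labora, J.~G\'omez-Serrano, J.~Shi and G.~Staffilani,
\emph{Non-radial implosion for the defocusing nonlinear Schr\"odinger equation in
$\T^d$ and $\R^d$}, arXiv:2410.04532.

\bibitem{CF} R.~Carles and E.~Faou, \emph{Energy cascades for NLS on the torus},
Discrete Contin. Dyn. Syst. \textbf{32} (2012), 2063--2077.

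\bibitem{Ch} X.~Chen, \emph{Infinite cascades for the defocusing cubic nonlinear
Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{CKSTT08} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao,
\emph{Global well-posedness and scattering for the energy-critical nonlinear
Schr\"odinger equation in $\R^3$}, Ann. of Math. \textbf{167} (2008), 767--865.

\bibitem{CKSTT10} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao,
\emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear
Schr\"odinger equation}, Invent. Math. \textbf{181} (2010), 39--113.

\bibitem{GV} J.~Ginibre and G.~Velo, \emph{On a class of nonlinear Schr\"odinger
equations. I}, J. Funct. Anal. \textbf{32} (1979), 1--32.

\bibitem{H} S.~Herr, \emph{The quintic nonlinear Schr\"odinger equation on
three-dimensional Zoll manifolds}, Amer. J. Math. \textbf{135} (2013), 1271--1290.

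\bibitem{HTT} S.~Herr, D.~Tataru and N.~Tzvetkov, \emph{Global well-posedness of the
energy-critical nonlinear Schr\"odinger equation with small initial data in
$H^1(\T^3)$}, Duke Math. J. \textbf{159} (2011), 329--349.

\bibitem{IP} A.~D.~Ionescu and B.~Pausader, \emph{The energy-critical defocusing NLS
on $\T^3$}, Duke Math. J. \textbf{161} (2012), 1581--1612.

\bibitem{Ka} T.~Kato, \emph{On nonlinear Schr\"odinger equations}, Ann. Inst. H.
Poincar\'e Phys. Th\'eor. \textbf{46} (1987), 113--129.

\bibitem{Kw} B.~Kwak, \emph{Global well-posedness of the energy-critical nonlinear
Schr\"odinger equations on $\T^d$}, arXiv preprint, 2024.

\bibitem{Me} F.~Merle, \emph{Construction of solutions with exactly $k$ blow-up points
for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys.
\textbf{129} (1990), 223--240.

\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel, \emph{On blow up
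for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent.
Math. \textbf{227} (2022), 247--413.

\bibitem{Ne} A.~I.~Neishtadt, \emph{The separation of motions in systems with rapidly
rotating phase}, J. Appl. Math. Mech. \textbf{48} (1984), 133--139.

\bibitem{OAI} OpenAI, \emph{Stable self-similar blowup for a supercritical defocusing
Schr\"odinger equation on the torus}, preprint, 2026, github.com/openai/math.

\bibitem{PTW} B.~Pausader, N.~Tzvetkov and X.~Wang, \emph{Global regularity for the
energy-critical NLS on $\mathbb S^3$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire
\textbf{31} (2014), 315--338.

\bibitem{T16} T.~Tao, \emph{Finite time blowup for an averaged three-dimensional
Navier--Stokes equation}, J. Amer. Math. Soc. \textbf{29} (2016), 601--674.

\bibitem{T16w} T.~Tao, \emph{Finite time blowup for high dimensional nonlinear wave
systems with bounded smooth nonlinearity}, Comm. Partial Differential Equations
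\textbf{41} (2016), 1204--1229.

\bibitem{T18} T.~Tao, \emph{Finite time blowup for a supercritical defocusing nonlinear
Schr\"odinger system}, Anal. PDE \textbf{11} (2018), 383--438.

\bibitem{Th} L.~Thomann, \emph{Instabilities for supercritical Schr\"odinger equations
in analytic manifolds}, J. Differential Equations \textbf{245} (2008), 249--280.

\bibitem{Vi} M.~Visan, \emph{The defocusing energy-critical nonlinear Schr\"odinger
equation in higher dimensions}, Duke Math. J. \textbf{138} (2007), 281--374.

\end{thebibliography}

\end{document}
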